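\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\Av}{\mathbb E}
\newcommand{\bK}{\mathbf K}
\newcommand{\bO}{\mathbf O}
\newcommand{\bk}{\mathbf k}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\rr}{\mathfrak r}
\newcommand{\uu}{\mathsf u}
\newcommand{\tx}{\tilde x}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ht}{ht}
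\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\mn}{min}

\title{Polynomial equidistribution of semisimple periods\\
and of partial lattices of fixed discriminant\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected semisimple group over a global function field
of any characteristic. We prove that the adelic periods of semisimple
subgroups of $G$ with bounded weights equidistribute, with an error bounded by
a negative power of the least height of a rational obstruction, times a factor
measuring ramification. The quotient need not be compact, the subgroups need
not be maximal, and no splitting condition is imposed. In odd characteristic,
we deduce the joint equidistribution, with a power saving, of the spans,
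shapes and orthogonal shapes of the primitive partial lattices of a single
discriminant, and a local--global principle for quadratic bundles in
codimension three. The proof combines a drift argument on a flag variety, at
one place of large degree, with a closing lemma based on linear algebra.
\end{abstract}

\section{Introduction}

A primitive sublattice of rank $\mm$ of $\mathbb Z^d$ has a linear span, a
shape, and an orthogonal lattice of rank $\nn=d-\mm$. The distribution of these
objects over all sublattices of discriminant at most $D$ was studied by Maass
\cite{Maa}, Schmidt \cite{Sch} and Horesh and Karasik \cite{HK}. The problem is
much harder for discriminant exactly $D$, see \cite{AES,ERW,AMW}. The lattices
then come from closed adelic orbits, or \emph{periods}, of groups that vary
with $D$. For semisimple groups in characteristic zero, periods are understood
through the theorems of Ratner \cite{Rat}, Mozes and Shah \cite{MS} and
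Gorodnik and Oh \cite{GO}. Polynomial rates were obtained in \cite{EMV,EMMV}
and, for all semisimple periods in compact quotients, by Einsiedler,
Lindenstrauss, Mohammadi and Wieser \cite{ELMW}.

Over global function fields, Horesh and Paulin \cite{HP} proved an effective
joint equidistribution theorem for the partial lattices of a given covolume.
The covolume is a discrete parameter in this setting, and fixing it still sums
over exponentially many discriminants. To isolate one discriminant, one needs
an equidistribution theorem for periods in positive characteristic. Measures
invariant under semisimple groups were classified by Einsiedler and Ghosh
\cite{EG} in large characteristic, and by Mohammadi and Salehi Golsefidy
\cite{MSG} in general. Mohammadi and Tamam \cite{MoT} obtained a rate for a
particular class of adelic homogeneous sets, in connection with property
$(\tau)$. In this paper we prove a polynomial rate for general semisimple
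periods, in every characteristic. We begin with the application to partial
lattices.

\medskip
Let $F$ be the function field of a smooth projective geometrically connected
curve $\mathbf C$ over a finite field $\FF$ of characteristic $p$, with adele
ring $\A$. For a place $\pp$, we write $F_\pp$, $O_\pp$, $\pi_\pp$, $q_\pp$ for
the completion, its valuation ring, a uniformizer and the order of the residue
field. Fix a place $\nu$, let $R_\nu$ be the ring of functions regular outside
$\nu$, and put $|D|=\#(R_\nu/DR_\nu)$.

Assume for the moment that $p$ is odd, and let $Q$ be a nondegenerate quadratic
form in $d=\mm+\nn$ variables over $\FF$. A \emph{primitive $\mm$-lattice} is a
submodule $\Lambda$ of $R_\nu^d$ generated by $\mm$ vectors of a basis of
$R_\nu^d$. We denote by $V_\Lambda$ its $F_\nu$-span and by $\Lambda^\perp$ its
orthogonal in $R_\nu^d$. Its \emph{discriminant} is the determinant of its Gram
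matrix, defined modulo squares of $\FF^\times$. Its \emph{shape} $\sh\Lambda$
is the isomorphism class of the subbundle of $\mathcal O_{\mathbf C}^d$ that it
spans.

Let $D\in R_\nu$ be nonzero, and let $\mathcal G$ be an orbit of
$\SO_Q(O_\nu)$ in the Grassmannian of $\mm$-planes of $F_\nu^d$, with invariant
probability measure $\mu_{\mathcal G}$. Let $\PL(D,\mathcal G)$ be the finite
set of primitive $\mm$-lattices of discriminant $D$ with
$V_\Lambda\in\mathcal G$. Their shapes and orthogonal shapes have determinant
$\mathcal O(-\ell\nu)$, for an integer $\ell$ determined by $(D,\mathcal G)$
and satisfying $q_\nu^{2\ell}\ge|D|$. Let $\Sh_k(\ell)$ be the set of classes of
bundles of rank $k$ with this determinant. We give it the probability measure
$\mu_k$ proportional to $1/\#\mathrm{Aut}$. When $k$ divides $\ell$, a twist
identifies it with the space of shapes of \cite{HP}.

\begin{theo}\label{th:lattices}
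Assume that $\mm=1$ and $\nn\ge3$, or that $3\le\mm\le\nn$. There exists
$\delta>0$ with the following property. Suppose that $\PL(D,\mathcal G)$ is
nonempty and, if $\mm\geq3$, that $D$ is not divisible by the $\mm$-th power of
a prime ideal. Then for every bounded function $f$ on
$\mathcal G\times\Sh_\mm(\ell)\times\Sh_\nn(\ell)$ that depends on its first
variable only modulo $\pi_\nu^j$, we have
\[
\frac1{\#\PL(D,\mathcal G)}\sum_{\Lambda\in\PL(D,\mathcal G)}
f(V_\Lambda,\sh\Lambda,\sh\Lambda^\perp)
=\int f\,d\mu_{\mathcal G}\,d\mu_\mm\,d\mu_\nn
+O\big(q_\nu^{\,j}\,|D|^{-\delta}\|f\|_\infty\big).
\]
The implied constant depends only on $F,\nu,Q$.
\end{theo}

No congruence condition on $D$ or on the covolume is needed. A condition on
power divisors also appears over $\mathbb Z$ in \cite{AMW}. The cases $\mm=2$
and $\nn=2$ involve tori, and we do not treat them.

\medskip
We now state the main result, in which $p$ is arbitrary. Let $G\subset\SL_N$ be
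a simply connected semisimple $F$-group. Let $X=G(F)\backslash G(\A)$, with
Haar probability measure $\mu_X$, and let $\K=G(\A)\cap\prod\SL_N(O_\pp)$. For
an effective divisor $\fa$, put $|\fa|=(\#\FF)^{\deg\fa}$. A function on $X$
has \emph{level} $\fa$ if it is invariant under the elements of $\K$ congruent
to $1$ modulo $\fa$.

A \emph{period} is a triple $Y=(H,\iota,g)$. Here $H$ is a simply connected
semisimple $F$-group, $g\in G(\A)$, and $\iota:H\to G$ is an $F$-homomorphism
with finite kernel that projects nontrivially to every $F$-simple factor of
$G$. Let $\mu_Y$ be the image of the Haar probability measure of
$H(F)\backslash H(\A)$ under $y\mapsto G(F)\iota(y)g$. We attach three
invariants to $Y$.

$\bullet$ Let $\W$ be a finite set of positive integers. We say that $Y$ has
\emph{type} $\W$ if there is a homomorphism over $\FF_p$ from $\SL_2$ to the
split form of $H$, nontrivial in each simple factor, such that the positive
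weights of $\diag(t,t^{-1})$ on $\operatorname{Lie}G$ lie in $\W$, for some
identification of this split form with $H$ over $\overline F$. This condition
depends only on the geometric conjugacy class of $\iota$. It excludes unbounded
Frobenius twists.

$\bullet$ Let $F_H$ be the smallest Galois extension of $F$ over which $H$ is
an inner form. Call a place $\pp$ \emph{bad} if
$g_\pp^{-1}\iota\,g_\pp:H\to\SL_N$ extends to no reductive $O_\pp$-model of
$H$. The \emph{ramification} of $Y$ is
\[
\rr(Y)=1+\operatorname{genus}(F_H)+\#\{\text{bad places}\}.
\]

$\bullet$ Let $e$ be a power of $p$, let $F'=\{x^e:x\in F\}$, and let $V$ be a
representation, with a chosen basis, of the Weil restriction
$G'=\Res_{F/F'}G$. For $\tx\in G(\A)$ and $w\in V(F')$, put
$\Ht_{\tx}(w)=\prod_\pp\|\tx_\pp^{-1}w\|_\pp$, using supremum norms. The
\emph{height} of $Y$ is
\[
\Ht(Y)=\inf\{\Ht_g(w): w\in V(F')\text{ is fixed by }\iota(H(\A))
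\text{ and not by }G(\A)\}.
\]

\begin{theo}\label{th:main}
Given $G$ and $\W$, there exist $e$ and $V$ as above and $C,\delta>0$ such
that, for every period $Y$ of type $\W$ and every bounded function $f$ on $X$
of level $\fa$, we have
\[
|\mu_Y(f)-\mu_X(f)|\le C\,\rr(Y)\,|\fa|\,\Ht(Y)^{-\delta}\,\|f\|_\infty .
\]
If $p$ divides no element of $\W$, then one can take $e=1$.
\end{theo}

The stabilizer of a vector $w$ as above is a proper intermediate group, so
$\Ht(Y)$ plays the role of the minimal complexity of \cite{ELMW}. The subfield
$F'$ cannot be avoided: the Frobenius map of $\SL_2$ has Zariski dense image,
but its period is singular with respect to $\mu_X$.

Theorem \ref{th:main} allows noncompact $X$, but it is weaker than the theorem
of \cite{ELMW} in two respects. First, it contains the factor $\rr(Y)$. This
factor is logarithmic in the applications; it is $O(1+\log|D|)$ in Theorem
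\ref{th:lattices}. Second, one step of our proof uses an ultraproduct, so we do
not compute $C$ and $\delta$ or their dependence on $G$.

Our second application is an analogue of the local--global principle of
Ellenberg and Venkatesh \cite{EV}, see also \cite{ELMW}. By a \emph{quadratic
bundle} we mean a vector bundle on $\mathbf C$ with a nondegenerate quadratic
form on its generic fibre.

\begin{theo}\label{th:LG}
Let $p$ be odd and let $\mathcal E$ be a quadratic bundle of rank $d$. There
exists $A>0$ with the following property. Let $\mathcal M$ be a quadratic
bundle of rank at most $d-3$, all of whose line subbundles have degree at most
$-A\log(2+|\deg\mathcal M|)$. If $\mathcal M\otimes O_\pp$ is isometric to a
primitive submodule of $\mathcal E\otimes O_\pp$ for every $\pp$, then
$\mathcal M$ is isometric to a subbundle of $\mathcal E$.
\end{theo}

We prove Theorem \ref{th:main} at one place $v$ whose residue field has order a
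small power of $\Ht(Y)$. A bounded number of steps of the dynamics then gives a
power saving. The almost invariance group of $\mu_Y$ inside a horospherical
group $U^+$ is described in Section \ref{sec:U}. In Subsection \ref{sub:drift}
we show that the displacements between nearby generic points nearly preserve
the orbit of this group in the flag variety. If the group is proper, the
displacements therefore generate a group lying close to a hypersurface. The
closing lemma of Subsection \ref{sub:closing} rules this out when $\Ht(Y)$ is
large. We use no exponential map, no invariant complement and no
classification of intermediate groups, which is why small characteristics are
allowed.

Several ingredients adapt known ideas. Extra invariance is produced by
polynomial drift, as in \cite{Rat,MaT}, and made quantitative by a spectral
gap, as in \cite{EMV,EMMV,MoT}. Lemma \ref{lem:U} is a variant of a proposition
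of \cite{MSG} on unipotent groups normalized by a torus. Closing and avoidance
arguments in characteristic zero appear in \cite{EMV,LMMS}. The passage from
lattices to periods in Section \ref{sec:appl} follows \cite{EV,AES,AMW}.

\section{Notation and preliminary estimates}

The letter $C$ denotes large constants and $\theta$ small positive constants.
They may change from line to line. Like the constants implied by $\ll$, they
depend only on $F$, $G$, $\W$ and the fixed representations in use. We write
$\Av$ for an average, and $(hf)(x)=f(xh)$.

\subsection{On heights and reduction theory}

We use the normalized absolute values of $F$, also on $F'$. For
$\tx\in G(\A)$, let $\|\tx\|=\prod\|\tx_\pp\|_\pp$. Heights in
$F$-representations of $G$ are defined like those in $V$, and the height of a
subspace is that of its Pl\"ucker vector. The heights $\Ht_{\tx}$ and $\Ht_1$
agree up to a factor $O(\|\tx\|^C)$. Hence $O((T\|\tx\|)^C)$ lines have height
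at most $T$, for $T\geq1$. After changing finitely many norms on $V$ to
equivalent ones, we may assume that $\Ht_{\tx k}=\Ht_{\tx}$ on $V$ for all
$k\in\K$.

Let $X(T)$ be the set of points of $X$ having a representative of norm at most
$T$. The stabilizer in $\K$ of such a point has order $O(T^C)$. Therefore
\begin{equation}\label{eq:orbits}
X(T)\text{ consists of }O(T^C)\text{ orbits of }\K,
\text{ each of }\mu_X\text{-measure}\gg T^{-C}.
\end{equation}
For an $F$-representation $E$ of $G$ and $x=G(F)\tx$, let $\mn_E(x)$ be the
least value of $\Ht_{\tx}$ on $E(F)\smallsetminus\{0\}$. If $E$ has finite
kernel, then
\begin{equation}\label{eq:mahler}
x\in X\big(C+C\mn_E(x)^{-C}\big).
\end{equation}
Indeed, by reduction theory \cite{Har,Spr}, $G(\A)$ is the product of $G(F)$,
of $S(F_\nu)$ for a maximal split torus $S$, and of a compact set. For
$\tx\in S(F_\nu)$, the bound follows by testing on the weight vectors of $S$.

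\subsection{Good places}\label{sub:good}

Fix a period $Y$ of type $\W$ and write $\mu=\mu_Y$. A place $v$ is \emph{good}
if it is not bad, splits completely in $F_HF_G$, and lies outside a fixed
finite set, away from which the closure of $G$ in $\SL_N$ is reductive and the
fixed representations are integral.

\begin{lemm}\label{lem:good}
If $T\ge C\rr(Y)^2$, there is a good place with $T/C\le q_v\le T$.
\end{lemm}

\begin{proof}
The Galois extension $F_HF_G/F$ has bounded degree and genus $O(\rr(Y))$. Let
$j$ be a multiple of its degree and put $T'=(\#\FF)^j$. By Weil's bound, at
least $(T'/C-C\rr(Y)\sqrt{T'})/j$ places of degree $j$ split completely. This
exceeds the number of excluded places once $T'/\rr(Y)^2$ is large.
\end{proof}

Let $v$ be good, and write $q,O,\pi$ for $q_v,O_v,\pi_v$. The reductive models
of $G$ and $H$ over $O$ are split. Composing the homomorphism in the definition
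of the type with $g_v^{-1}\iota\,g_v$ gives an $O$-homomorphism
$\varphi:\SL_2\to G$. It is nontrivial in each simple factor, and
$\varphi(\SL_2(F_v))$ preserves $\mu$. Its matrix entries have bounded weights,
hence bounded degree. Put
\[
\lambda(t)=\varphi(\diag(t,t^{-1})),\qquad a=\lambda(\pi),\qquad
\uu^+(t)=\varphi\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
\uu^-(t)=\varphi\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
We identify $G$ over $O$ with a Chevalley group defined over $\FF_p$, so that
$\lambda$ is a cocharacter of the standard torus. There are finitely many
possibilities for $\lambda$.

Let $K(m)$ be the kernel of $G(O)\to G(O/\pi^m)$. Fix a divisor $\fa$ with
$|\fa|<q$, and let $\K^v$ be the group of elements of $\K$ that are trivial at
$v$ and congruent to $1$ modulo $\fa$. An \emph{$m$-cell} is an orbit of
$K(m)\K^v$ in $X$. The following form of property $(\tau)$ is proved in
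Appendix \ref{app}.

\begin{lemm}\label{lem:mix}
Let $q\ge C$, $m\ge1$, $R\geq0$ and $h\in\SL_2(O)\diag(\pi^R,\pi^{-R})\SL_2(O)$.
If $f_1,f_2\in L^2(\mu)$ are $K(m)$-invariant and have mean zero, then
\[
|\langle\varphi(h)f_1,f_2\rangle|\le q^{Cm-\theta R}\|f_1\|_2\|f_2\|_2 .
\]
The same holds in $L^2(\mu_X)$.
\end{lemm}

\begin{lemm}\label{lem:fixed}
For almost every $y\in H(\A)$, the point $\tx=\iota(y)g$ has the following
property. If $w$ is a rational vector in a given representation of $G'$ and
$\uu^+(F_v)$ fixes $\tx_v^{-1}w$, then $\iota(H(\A))$ fixes $w$. In particular
$\Ht_{\tx}(w)=\Ht_g(w)$.
\end{lemm}

\begin{proof}
For each of the countably many $w$, the hypothesis is a Zariski closed
condition on $y_v$ in $\Res_{F/F'}H$. This group is smooth and connected
\cite[\S A.5]{CGP}, so the condition holds either on a null set or everywhere.
In the second case $w$ is fixed by a normal subgroup of $H(F_v)$ that is
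noncentral in each simple factor. This subgroup is all of $H(F_v)$, which is
Zariski dense in $\Res_{F/F'}H$.
\end{proof}

\subsection{Nondivergence}

The next proof is an ultrametric version of the argument of Kleinbock and
Margulis \cite{KM}. We include it because we need uniformity in $q$.

\begin{lemm}\label{lem:nondiv}
Fix an $F$-representation $E$ of $G$ and $0<\rho\le1$. Assume that
$\Ht_g(W)\ge\rho$ for every $H$-invariant subspace $W$ of $E(F)$. Then for all
$m\ge1$, we have $\mu\{\mn_E<\rho\,q^{-Cm}\}\le q^{-m}$.
\end{lemm}

\begin{proof}
Let $\tx$ be as in Lemma \ref{lem:fixed}, applied with $e=1$ to $\bigwedge E$.
Put $h_t(W)=\Ht_{\tx\uu^+(t)}(W)$. Up to a constant factor, this is the norm of
a polynomial map in $t$ of degree at most some fixed $d_1$. Factoring a largest
coordinate shows that, for $t$ uniform in any ball $B\subset F_v$,
\begin{equation}\label{eq:good}
\operatorname{Prob}\big(h_t(W)<\varepsilon\sup\nolimits_Bh(W)\big)
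\le d_1\varepsilon^{1/d_1}.
\end{equation}
In particular, the supremum over a maximal proper subball of $B$ is at least
$q^{-C}\sup_Bh(W)$.

Only finitely many $W$ have $h_0(W)<\rho$, and for each of them $h_t(W)$ is
unbounded by Lemma \ref{lem:fixed}. So every large enough ball $B_0\ni0$
satisfies $\sup_{B_0}h(W)\ge\rho$ for all $W$. Choose $t$ uniformly in $B_0$,
and let $B_0\supset B_1\supset\cdots$ be the successive balls containing $t$.
We build a flag, starting from $\{0,E\}$. At step $j$, as long as some new $W$
is comparable to all members of the flag and has $\sup_{B_j}h(W)<\rho$, we add
one such $W$, chosen by a fixed rule.

A subspace added at step $j$ has $\sup_{B_{j-1}}h(W)\ge\rho$, since otherwise
step $j-1$ would not have ended. Hence $\sup_{B_j}h(W)\ge\rho q^{-C}$. There
are at most $\dim E$ additions. We apply \eqref{eq:good} to each, conditionally
on the ball at which it occurs. With probability at least $1-q^{-m}$, all
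members of the final flag then satisfy $\rho q^{-Cm}\le h_t(W)\le1$. Every
other subspace comparable to all of them has $h_t\ge\rho$.

Given a line $l$, let $W$ be the largest member of the flag not containing $l$.
Then $W+l$ is comparable to all members, and
$h_t(l)\ge h_t(W+l)/h_t(W)\ge\rho q^{-Cm}$. The lemma follows from the
invariance of $\mu$ and Fatou's lemma, by letting $B_0$ increase to $F_v$.
\end{proof}

We will always assume that $V$ contains $\bigwedge F^N$, viewed as a space over
$F'$. By the Riemann--Roch theorem, an $F$-line of height less than $1$
contains a vector whose height over $F'$ is $O(1)$. Also, a $G$-fixed vector
has height at least $1$. So if $\Ht(Y)\ge q\ge C$, then Lemma \ref{lem:nondiv}
applies with $E=F^N$ and $\rho=1$. With \eqref{eq:orbits} and
\eqref{eq:mahler}, we obtain for all $m\ge1$ that
\begin{equation}\label{eq:tight}
\mu(X(q^{Cm}))\ge1-q^{-m-1},\quad\text{and }X(q^{Cm})
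\text{ has at most }q^{C'm}\ m\text{-cells}.
\end{equation}

\section{Subgroups of horospherical groups normalized by a torus}\label{sec:U}

In this section $G$ is a Chevalley group and $\lambda$ is as above. Let $U^+$
be the product of the root groups on which $\lambda$ has positive weight, and
let $P^-$ be the opposite parabolic subgroup. Root coordinates identify $U^+$
with a sum $\bigoplus_{i\in\W}\mathfrak u_i$ of vector spaces, and conjugation
by $\lambda(t)$ is $(x_i)\mapsto(t^ix_i)$. The group law is weighted
homogeneous. In particular,
\begin{equation}\label{eq:law}
\text{if }s_j=0\text{ for }j<i,\quad\text{then }(sx)_j=x_j\text{ for }j<i
\text{ and }(sx)_i=s_i+x_i .
\end{equation}

Let $\bk$ be an infinite ultraproduct of finite fields of characteristic $p$.
It is perfect, and by Weil's bound each of its elements is a sum of two $i$-th
powers, for every $i$. Let $\bK=\bk((\pi))$ and $\bO=\bk[[\pi]]$. We use the
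notation $a$ and $K(m)$ over $\bO$ as well, and we put
$U^+_R=a^RU^+(\bO)a^{-R}$.

For $n\ge1$, $k\in K(n)$ and $u\in U^+(\bO)$, there is a unique decomposition
\begin{equation}\label{eq:star}
ku=(k*u)\,b,\qquad k*u\in u\,(U^+\cap K(n)),\quad b\in P^-\cap K(n).
\end{equation}
This is the action of $K(n)$ on the subset $U^+(\bO)$ of the flag variety
$G/P^-$. The coordinates of $k*u$ have the form $f_1(ku)/f_0(ku)$, for fixed
$f_0,f_1\in\FF_p[G]$ such that $f_0(ku)$ is a unit. For $R\ge0$, the element
$b'=a^{-R}ba^R$ lies in $K(n)$, and
$k*(ua^Rxa^{-R})=(k*u)\,a^R(b'*x)a^{-R}$ for $x\in U^+(\bO)$. Hence, for
$0\le m\le n$,
\begin{equation}\label{eq:perm}
K(n)\text{ permutes the left cosets of }a^R(U^+\cap K(m))a^{-R}
\text{ in }U^+(\bO).
\end{equation}

For a power $e$ of $p$, we write $\bK^{[e]}$ and $\bO^{[e]}$ for the sets of
$e$-th powers. Every $x\in\bK$ can be written uniquely as
$x=\sum_{0\le j<e}\pi^j\,c_{e,j}(x)^e$. A map between affine spaces over $\bK$
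has \emph{class} $(e,d)$ if it is given by polynomials of degree at most $d$ in
the $c_{e,j}$ of the coordinates. The maps $c_{e,j}$ are additive, the
$c_{e,j}(xy)$ are bilinear in the $c_{e,j'}(x)$ and $c_{e,j''}(y)$, and
$c_{e,j}\circ c_{e',j'}=c_{ee',j'+e'j}$. So sums, products and composites of
maps of bounded class have bounded class. Such maps are bounded and uniformly
continuous on bounded sets. We also have
\begin{equation}\label{eq:quot}
c_{e,j}(x/y)=c_{e,j}(xy^{e-1})/y .
\end{equation}

\begin{lemm}\label{lem:U}
There exist a power $e$ of $p$ and integers $d_0,d_1$, depending only on $G$
and $\W$, with $e=1$ if $p$ divides no element of $\W$, such that the following
holds. Let $U$ be a subgroup of $U^+(\bK)$ normalized by $\lambda(\bK^\times)$,
and let $U_0=U\cap U^+(\bO)$.
\begin{enumerate}
\item There is a $\lambda(\bK^\times)$-stable $\bK^{[e]}$-subspace $\Sigma$ of
$\bigoplus\mathfrak u_i(\bK)$ such that each coset $Ux$ meets $\Sigma$ in
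exactly one point $\tau(x)$. The map $\tau$ commutes with
$\lambda(\bK^\times)$ and has class $(e,d_1)$.
\item There is a bijection $\Phi:\bO^r\to U_0$, given by polynomials over
$\bO$, whose inverse is uniformly continuous.
\item If $U\ne U^+(\bK)$, there is a polynomial $\psi$ of degree at most $d_0$
on $\Res_{\bK/\bK^{[e]}}G$ that is not identically zero on $U^+(\bO)$, and such
that $\psi(k)$ has valuation at least $R-O_U(1)$ whenever $k\in K(1)$ and
$k*1\in U_0U_R^+$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $i\in\W$, write $i=e_ii'$ with $e_i$ a power of $p$ and $i'$ prime to $p$.
The finite sums of polynomials $(by+c)^{i'}$, with $b,c\in\bk$, form a
$\bk$-subspace of $\bk[y]$. It contains all the $(y+c)^{i'}$, hence it contains
$i'y$ by Vandermonde's determinant. Taking $e_i$-th powers gives an identity
$y^{e_i}=\sum_j(b_jy+c_j)^i$.

Let $M_i$ be the additive group of the components $s_i$ of those $s\in U_0$
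with $s_j=0$ for $j<i$. For such an $s$, put
\[
\sigma_s(y)=\prod_j\lambda(b_jy+c_j)\,s\,\lambda(b_jy+c_j)^{-1},
\]
where a factor is read as $1$ if $b_jy+c_j=0$. This is a polynomial map over
$\bO$, of degree at most $\max\W$ by homogeneity. It sends $\bK$ into $U$ and
$\bO$ into $U_0$. By \eqref{eq:law}, its components of weight less than $i$
vanish, and its component of weight $i$ is $y^{e_i}s_i$. So $M_i$ is an
$\bO^{[e_i]}$-submodule of $\mathfrak u_i(\bO)$, and is therefore free of
finite rank.

Lift a basis $(\xi_l)$ of $M_i$ to $U_0$ and multiply the corresponding maps
$\sigma_s(y_l)$. We get a polynomial map $\sigma_i:\bK^{r_i}\to U$ whose
component of weight $i$ is $\sum_ly_l^{e_i}\xi_l$. Let $V_i$ be the
$\bK^{[e_i]}$-span of $M_i$. Choose a $\bK^{[e_i]}$-complement $\Sigma_i$ of
$V_i$ in $\mathfrak u_i(\bK)$, and put $\Sigma=\bigoplus\Sigma_i$. It is stable
under $\lambda(\bK^\times)$ because $t^i\in\bK^{[e_i]}$.

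(1) Given $x$, we run through the weights in increasing order. At weight $i$,
we multiply on the left by the unique $\sigma_i(y)^{-1}$ that brings the
component of weight $i$ into $\Sigma_i$. The $y_l^{e_i}$ are
$\bK^{[e_i]}$-linear forms in the current component, so $y$ depends on that
component through a map of class $(e_i,1)$. By \eqref{eq:law}, we obtain
\[
x=\Big(\prod_{i\in\W}\sigma_i(y^{(i)})\Big)\,\tau(x),\qquad\tau(x)\in\Sigma,
\]
where $\tau$ and the $y^{(i)}$ have bounded class. They are ordinary
polynomials if all $e_i$ equal $1$.

For uniqueness, suppose that $sc=c'$ with $c,c'\in\Sigma$ and $1\ne s\in U$.
Let $s_i$ be the first nonzero component of $s$. A conjugate of $s$ by a power
of $a$ lies in $U_0$, so $s_i\in V_i$. But $s_i=c_i'-c_i\in\Sigma_i$, a
contradiction. The equivariance of $\tau$ follows from uniqueness.

(2) Take $\Phi=\prod_i\sigma_i$. If $x\in U_0$, then by induction the element
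reached at weight $i$ lies in $U_0$ and its lower components vanish. So its
component of weight $i$ lies in $M_i$, and $y^{(i)}$ is integral. Thus $\Phi$
is bijective, with inverse $x\mapsto(y^{(i)})$.

(3) Since $\Sigma\ne0$, some coordinate $\tau_1$ of $\tau$ is not identically
zero on $U^+(\bO)$. For $k=ub\in U^+P^-$, put
$\psi(k)=(f_0(k)^{d_1}\tau_1(u))^e$. The maps $c_{e,j}^{\,e}$ are
$\bK^{[e]}$-linear forms on $\bK$. So by \eqref{eq:quot}, $\psi$ is a
polynomial of bounded degree on the Weil restriction. Finally,
$\tau(U_0U_R^+)=a^R\tau(U^+(\bO))a^{-R}$, and $\tau(U^+(\bO))$ is bounded.
\end{proof}

The identifications of $G\subset\SL_N$ with a Chevalley group form finitely
many classes modulo conjugation, and conjugation preserves degrees. So, after
enlarging $d_0$, we may measure degrees in the $F'$-coordinates of the matrix
entries.

\section{Equidistribution of semisimple periods}

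We take $e$ and $d_0$ from Lemma \ref{lem:U}. Let $V_0$ be the space of
polynomials of degree at most $d_0$ on $G'$, and let $\varrho$ be the action of
$G'$ on $V_0$ by right translation. The group $G'$ acts on $\End V_0$ by left
multiplication. The representation in Theorem \ref{th:main} is
\[
V=\textstyle\bigwedge F^N\ \oplus\ \bigwedge\End V_0 .
\]
We keep the notation of Subsection \ref{sub:good}.

\subsection{A closing lemma}\label{sub:closing}

Let $\omega$ be the law of $\varphi(k_1)a^e\varphi(k_2)$, where $k_1,k_2$ are
independent and uniform in $\SL_2(O)$. It is invariant under inversion.

\begin{lemm}\label{lem:contract}
For $q\ge C$, there is a seminorm $\|\cdot\|_*$ on $V(F'_v)$ whose kernel is
the space of $\varphi(\SL_2(F_v))$-fixed vectors, and there is $s>0$, such that
for every $\xi$ outside this kernel,
\[
\int\|h^{-1}\xi\|_*^{-s}\,d\omega(h)\le q^{-\theta}\|\xi\|_*^{-s}.
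\]
\end{lemm}

\begin{proof}
Let $O'$ be the valuation ring of $F'_v$, with uniformizer $\pi^e$, and let
$S=\Res_{O/O'}\SL_2$. The coordinates of $h\mapsto\varphi(h)\xi$ are functions
of degree at most $C$ on $S$. Let $\mathcal P$ be the lattice of such functions
that are regular over $O'$, modulo constants, with $S$ acting by right
translation. It is defined over $\FF_p[[\pi^e]]$, independently of $q$. Let
$\|\xi\|_*$ be the largest norm of these coordinates with respect to
$\mathcal P$. This seminorm is $\SL_2(O)$-invariant and has the required
kernel.

The special fibre $\bar S$ is smooth and connected. It is generated by its two
unipotent triangular subgroups, whose elements are commutators with the
diagonal $\mathbb G_m$. So $\bar S$ has no additive character, and hence it
fixes no nonzero vector of $\mathcal P/\pi^e\mathcal P$. Consider a submodule
of this space on which $\mathbb G_m$ has no positive weight. By Weyl symmetry
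all its weights are zero, so $\bar S$ acts trivially on it, and it is zero.

Therefore, if $\eta\in\mathcal P$ is primitive, the part of $k\eta$ of positive
weight is primitive unless the reduction of $k\in S(O')$ lies in a hypersurface
of bounded degree. This has probability $O(1/q)$. So
$\|h^{-1}\xi\|_*\ge q\|\xi\|_*$ with $\omega$-probability $1-O(1/q)$, while
$\|h^{-1}\xi\|_*\ge q^{-C}\|\xi\|_*$ always holds. Take $s=1/(2C)$.
\end{proof}

For $\Omega\subset X$, let $\Delta_n(\Omega)$ be the group generated by the
$k\in K(n)$ such that $\Omega k\cap\Omega\ne\emptyset$.

\begin{prop}\label{prop:closing}
For every $n\ge1$ there exists $M$ such that the following holds whenever
$q\ge M$ and $\Ht(Y)>q^M$. If $\Omega\subset X$ is measurable and
$\K^v$-invariant with $\mu(\Omega)>1/2$, then for every
$\psi\in V_0\otimes F'_v$, we have
\[
\sup_{G(O)}|\psi|\le q^M\sup_{\Delta_n(\Omega)}|\psi| .
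\]
\end{prop}

\begin{proof}
By \eqref{eq:tight}, some $n$-cell in $X(q^C)$ meets $\Omega$ in a set
$\Omega_0$ with $\mu(\Omega_0)\ge q^{-Cn}$. Put
$\varepsilon=\mu(\Omega_0)/q$.

\smallskip\noindent\textbf{Step 1.} We claim that for every $b\ge1$ there is
$R=R(b,n)$ such that, if $\Ht(Y)>q^b$, then all $x=G(F)\tx\in\Omega_0$ outside
a set of measure at most $2\varepsilon$ have the following property.
\begin{quote}
$(*)$ For every $w\in V(F')$ not fixed by $G(\A)$ with $\Ht_{\tx}(w)\le q^b$,
there is $h$ in the support of $\omega^{*2R}$ with $xh\in\Omega_0$ and
$\Ht_{\tx h}(w)>q^b$.
\end{quote}
Let $P$ be the self-adjoint averaging operator defined by $\omega$. Let
$\Omega_1$ be the set of $x\in\Omega_0$ with
$P^{2R}1_{\Omega_0}(x)\le\varepsilon$. Then
\[
\mu(\Omega_1)^2\le\|P^R1_{\Omega_1}\|_2^2
=\langle P^{2R}1_{\Omega_1},1_{\Omega_1}\rangle\le\varepsilon\mu(\Omega_1),
\]
so $\mu(\Omega_1)\le\varepsilon$.

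Let $\widehat X$ be the quotient by $G(F)$ of the set of pairs $(\tx,F'w)$,
where $w\in V(F')$ and $\|\tx_v^{-1}w\|_*\ne0$. It has countable fibres over
$X$. Let $\hat\mu$ be the measure on $\widehat X$ obtained from $\mu$ and the
counting measure on the fibres. It is invariant under $\varphi(\SL_2(F_v))$.
By the product formula,
\[
\Psi=\Big(\|\tx_v^{-1}w\|_*\prod_{\pp\ne v}\|\tx_\pp^{-1}w\|_\pp\Big)^{-s}
\]
is a well-defined positive function on $\widehat X$. Lemma \ref{lem:contract}
gives $P\Psi\le q^{-\theta}\Psi$. By Schur's test, $P$ has norm at most
$q^{-\theta}$ on $L^2(\hat\mu)$.

Let $Z$ be the set of classes of pairs $(\tx,F'w)$ with $x\in\Omega_0$ and $w$
as in $(*)$. By Lemma \ref{lem:fixed} and since $\Ht(Y)>q^b$, it is contained
in $\widehat X$ up to a null set. Counting lines gives $\hat\mu(Z)\le q^{Cb}$.
Hence $\langle P^{2R}1_Z,1_Z\rangle\le q^{Cb-2\theta R}\le\varepsilon^2$ for a
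suitable $R=R(b,n)$. So, for $x$ outside a set of measure at most
$\varepsilon$, we have $P^{2R}1_Z\le\varepsilon$ at all points of $Z$ above
$x$. If moreover $x\notin\Omega_1$, then $(*)$ holds.

\smallskip\noindent\textbf{Step 2.} Let $J=\dim\End V_0$. For $0\le j\le J$,
define inductively $b_j=C(1+\sum_{l<j}R_l)$ and $R_j=R(b_j,n)$. Put
$R=\sum R_j$. If $M$ is large enough, some $x\in\Omega_0$ satisfies $(*)$ for
all these pairs $(b_j,R_j)$. Choose a representative with $\|\tx\|\le q^C$.

Whenever $h\in\varphi(\SL_2(F_v))$ and $xh\in\Omega_0$, we can write
$\tx h=\gamma\tx kk'$ with $\gamma\in G(F)$, $k\in K(n)$ and $k'\in\K^v$. Then
\begin{equation}\label{eq:return}
k\in\Delta_n(\Omega),\quad\tx_v^{-1}\gamma\tx_v=hk^{-1},\quad
\|\gamma\|\le q^C\|h\|,\quad\Ht_{\tx h}(w)=\Ht_{\tx}(\gamma^{-1}w).
\end{equation}
We choose such elements $\gamma_0,\gamma_1,\dots$ inductively, with
$\|\gamma_j\|\le q^{C(1+R_j)}$. Let $\mathcal A_j\subset\End V_0$ be the unital
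$F'$-algebra generated by $\varrho(\gamma_0),\dots,\varrho(\gamma_{j-1})$. It
has a basis consisting of words of length at most $J$. So its Pl\"ucker vector
$w_j$ satisfies $\Ht_{\tx}(w_j)\le q^{b_j}$.

If $w_j$ is not fixed by $G(\A)$, then $(*)$ and \eqref{eq:return} give an
element $\gamma_j$ that does not preserve the line $F'w_j$. Hence
$\varrho(\gamma_j)\notin\mathcal A_j$, and the dimension increases. So $w_j$ is
fixed by $G(\A)$ for some $j\le J$. Since $1\in\mathcal A_j$, it follows that
$\mathcal A_j\otimes F'_v$ contains $\varrho(G(F_v))$.

\smallskip\noindent\textbf{Step 3.} Let $k_0\in G(O)$, and expand
$\varrho(\tx_vk_0\tx_v^{-1})$ in a basis of words of $\mathcal A_j$. By
Cramer's rule, the coefficients have absolute value at most $q^{CR}$. Indeed,
the denominator is a nonzero element of $F'$, and the product formula bounds it
below by $q^{-CR}$ at $v$. The function $y\mapsto\psi(\tx_v^{-1}y\tx_v)$ is a
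linear function of $\varrho(y)$. By \eqref{eq:return}, we get
\[
|\psi(k_0)|\le q^{CR}\,|\psi(h_1k_1^{-1}\cdots h_lk_l^{-1})|
\]
for some $l\le J$ and $k_1,\dots,k_l\in\Delta_n(\Omega)$. Here each $h_i$ is a
product of a bounded number of elements $\uu^\pm(t)$ with $|t|\le q^{CR}$.

Regard $\psi(h_1k_1^{-1}\cdots h_lk_l^{-1})$ as a polynomial over $F'_v$ in all
these parameters $t$. Its degree and number of variables are bounded. Since
$\mu(\Omega)>1/2$ and $\mu$ is invariant, $\Delta_n(\Omega)$ contains
$\uu^\pm(\pi^nO)$. So the polynomial is bounded by
$\sup_{\Delta_n(\Omega)}|\psi|$ when all parameters lie in $\pi^nO$. By
interpolation, it is bounded by $q^{C(R+n)}\sup_{\Delta_n(\Omega)}|\psi|$ at
the original parameters. As $R$ depends only on $n$, the result follows.
\end{proof}

\subsection{Displacements between generic points}\label{sub:drift}

Consider a sequence of periods $Y_i$ of type $\W$, good places $v_i$ and
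divisors $\fa_i$, with $q_{v_i}\to\infty$ and $|\fa_i|<q_{v_i}\le\Ht(Y_i)$. We
take the ultraproduct along a nonprincipal ultrafilter and drop the index $i$.
Ultraproducts of sets or functions are called \emph{internal}. By \L o\'s's
theorem, the preceding results hold for internal objects. The number $q$ is now
infinite. The letters $j,m,m',n,R,M$ will always denote ordinary integers.

The cocharacter $\lambda$ is constant along the ultrafilter. In the
ultraproduct of the fields $F_{v_i}$, consider the ring of elements bounded by
some $q^j$. Its quotient by the ideal of elements bounded by every $q^{-j}$ is
the field $\bK=\bk((\pi))$, where $\bk$ is the ultraproduct of the residue
fields. The ring $\bO/\pi^j$ is the ultraproduct of the finite rings
$O/\pi^j$. We do not distinguish a point over $\bK$ from its lifts in
statements that depend on it only modulo some $\pi^j$.

For $s\in U^+(\bK)$, let $\df_m(s)$ be the supremum of $|\mu(sf)-\mu(f)|$ over
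the internal functions $f$ that are constant on $m$-cells and satisfy
$|f|\le1$. It is nondecreasing in $m$. Define
\[
U=\{s\in U^+(\bK):\df_m(s)\le q^{-m}\text{ for all }m\}.
\]
For $s\in U$ we have $\df_m(s)\le q^{-j}$ for all $m$ and $j$. A translate of a
function constant on $m$-cells, by an element of norm at most $q^j$, is
constant on $(m+Cj)$-cells. Hence $U$ is a group. It contains $\uu^+(\bK)$ and
is normalized by $\lambda(\bK^\times)$. Let $U_0,\Sigma,\tau,\Phi$ be as in
Lemma \ref{lem:U}.

By Lemma \ref{lem:U} (2), the image of $U_0$ modulo $\pi^j$ is internal, so it
is an ultraproduct of finite groups. Averages over $U_0$, of internal functions
depending on $u$ only modulo $\pi^j$, are taken over these finite groups.

\begin{prop}\label{prop:drift}
There exists $n$ with the following property. For every $M$, there is an
internal $\K^v$-invariant set $\Omega$ with $\mu(\Omega)>1/2$, such that
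$k*1\in U_0U^+_M$ for all $k$ in the internal group $\Delta_n(\Omega)$.
\end{prop}

\begin{proof}
\textbf{Step 1.} There exists $m\ge1$ such that
\begin{equation}\label{eq:gap}
\df_m(c)>q^{-m}\quad\text{for all }c\in(\Sigma\cap U^+(\bO))\smallsetminus U_1^+.
\end{equation}
Indeed, $\Sigma\cap U^+(\bO)$ is a free $\bO^{[e]}$-module of finite rank, so
it is the image of some $\bO^{r'}$ under a polynomial map over $\bO$. The
parameters at which \eqref{eq:gap} fails define internal sets that decrease
with $m$. If they were all nonempty, they would have a common point, by
countable saturation. This would give an element $c\ne1$ of $\Sigma\cap U$,
contradicting Lemma \ref{lem:U} (1).

Choose $m'\ge m$ such that $\Phi^{-1}(u)$ modulo $\pi^{em}$ depends only on $u$
modulo $\pi^{m'}$. By a \emph{ball} we now mean a coset of $U_0\cap K(m')$ in
$U_0$. Each ball has relative measure at least $\eta=q^{-m'\dim G}$.

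\smallskip\noindent\textbf{Step 2.} We define generic points. By
\eqref{eq:tight}, there is a family $\mathcal C$ of at most $q^{Cm}$ $m$-cells
with total measure at least $1-q^{-m-1}$. Put
\[
\Theta_R(x)=\sum_{B\in\mathcal C}
\Big|\Av_{t\in\pi^{m'}O}\,1_B(x\,\uu^+(t)\,a^R)-\mu(B)\Big|\le2 .
\]
With $f=1_B-\mu(B)$, the square of the $L^2(\mu)$-norm of the term indexed by
$B$ is the average of $\langle\uu^+(t)f,f\rangle$ over $t\in\pi^{m'-2R}O$. By
Lemma \ref{lem:mix}, we get $\mu(\Theta_R)\le q^{Cm'-\theta R}$. The function
$\Theta_R$ is constant on $(m+CR)$-cells. So, by the definition of $U$, there
is $R_0\ge m'$ such that
\[
\int\Av_{u\in U_0}\Theta_R(xu)\,d\mu(x)\le\eta\,q^{-m-2}
\qquad\text{for all }R\ge R_0 .
\]
Let $\Omega$ be the set of $x$ such that
$\Av_{u\in U_0}\Theta_R(xu)\le\eta\,q^{-m-1}$ for $R_0\le R\le M$. Then
$\mu(\Omega)\ge1-M/q>1/2$.

Let $x\in\Omega$ and $R_0\le R\le M$, and let $\mathcal B$ be a ball. Since
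$\mathcal B$ is invariant under $\uu^+(\pi^{m'}\bO)$, we have
$\sum_{B\in\mathcal C}|\Av_{u\in\mathcal B}1_B(xua^R)-\mu(B)|\le q^{-m-1}$.
Hence, if $f$ is internal, constant on $m$-cells and bounded by $1$, then
\begin{equation}\label{eq:generic}
\big|\Av_{u\in\mathcal B}f(xua^R)-\mu(f)\big|\le4q^{-m-1}.
\end{equation}
Choose $n\ge m'$ such that $\tau(U^+\cap K(n))\subset U^+_{R_0}$. This choice
does not depend on $M$.

\smallskip\noindent\textbf{Step 3.} Let $k\in K(n)$ be such that $x$ and $xk$
both lie in $\Omega$. We prove that
\begin{equation}\label{eq:preserve}
k*U_0\subset U_0U_M^+.
\end{equation}
For $u\in U_0$, write $k*u=s(u)c(u)$ with $c(u)=\tau(k*u)$. By \eqref{eq:star}
and the choice of $n$, we have $c(u)\in U^+_{R_0}$. Therefore $s(u)\in U_0$ and
$s(u)\equiv u$ modulo $\pi^{m'}$.

Suppose that \eqref{eq:preserve} fails. Then the largest $R$ with
$c(U_0)\subset U_R^+$ satisfies $R_0\le R<M$. Put
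$c'(u)=a^{-R}c(u)a^R\in\Sigma\cap U^+(\bO)$, and choose $u_0$ such that
$c_0=c'(u_0)\notin U_1^+$. Let $\mathcal B$ be the ball containing $u_0$.

Substitute $u=\Phi(y)$ and $y_l=\sum_{j<e}\pi^jz_{l,j}^e$, with
$z\in\bO^{re}$. By \eqref{eq:quot}, each coordinate of $c'(u)$ is a quotient of
polynomials in $z$, whose denominator has integral coefficients and unit
values. The numerator thus has integral values. Since $\bk$ is infinite, it has
integral coefficients. By the choice of $m'$, it follows that
\begin{equation}\label{eq:const}
c'(u)\equiv c_0\pmod{\pi^m}\qquad\text{for all }u\in\mathcal B .
\end{equation}

Let $\mathcal N=a^R(U^+\cap K(m))a^{-R}$, a normal subgroup of $U_R^+$. For
$u\in\mathcal B$, Equation \eqref{eq:const} gives
$s(u)\mathcal N=(k*u)\mathcal Nc(u_0)^{-1}$. So by \eqref{eq:perm}, the rule
$u\mathcal N\mapsto s(u)\mathcal N$ defines an internal injection of
$\mathcal B\mathcal N/\mathcal N$ into itself. This set is an ultraproduct of
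finite sets, so the injection is a bijection.

Let $f$ be as in \eqref{eq:generic}. By \eqref{eq:star} and \eqref{eq:const},
for $u\in\mathcal B$ we have
\[
kua^R=s(u)\,a^R\,c'(u)\,(a^{-R}ba^R)\in s(u)\,a^R\,c_0\,K(m).
\]
The function $c_0f$ is also constant on $m$-cells, so $(c_0f)(xua^R)$ depends
only on $u\mathcal N$. Using the bijection, we obtain
\[
\Av_{u\in\mathcal B}f(xkua^R)=\Av_{u\in\mathcal B}(c_0f)(xua^R).
\]
Apply \eqref{eq:generic} to $xk$ on the left and to $x$ on the right. This
gives $\df_m(c_0)\le8q^{-m-1}$, contradicting \eqref{eq:gap}. So
\eqref{eq:preserve} holds.

By \eqref{eq:preserve} and \eqref{eq:perm}, the generators of
$\Delta_n(\Omega)$ and their inverses map the internal set $U_0U_M^+$ into
itself. Hence so does the whole internal group that they generate.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theo}\label{th:place}
There exists $A$ such that the following holds. Let $Y$ be a period of type
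$\W$, and let $v$ be a good place with $q_v\ge A$ and $\Ht(Y)\ge q_v^A$. Then
for every bounded $f$ of level $\fa$ with $|\fa|<q_v$, we have
\[
|\mu_Y(f)-\mu_X(f)|\le q_v^{-1}\|f\|_\infty .
\]
\end{theo}

\begin{proof}
Otherwise, take a counterexample with $\|f\|_\infty=1$ for each $A=1,2,\dots$,
and form the ultraproduct as in Subsection \ref{sub:drift}. Then $\Ht(Y)>q^M$
for every $M$.

Suppose that $U\ne U^+(\bK)$. Lift the polynomial $\psi$ of Lemma \ref{lem:U}
(3) to an internal element of $V_0\otimes F'_v$. Then
$\sup_{G(O)}|\psi|\ge q^{-j}$ for some $j$. Let $n$ be given by Proposition
\ref{prop:drift}, and let $M$ be given by Proposition \ref{prop:closing} for
this $n$. By Lemma \ref{lem:U} (3) and Proposition \ref{prop:drift}, applied
with a large enough integer, there is a $\K^v$-invariant set $\Omega$ with
$\mu(\Omega)>1/2$ such that $|\psi|\le q^{-M-j-1}$ on $\Delta_n(\Omega)$. This
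contradicts Proposition \ref{prop:closing}. Hence $U=U^+(\bK)$.

Put $f_R(x)=\Av_{u\in U^+(O)}f(xua^R)$. Since $a$ preserves $\mu$ and
$U=U^+(\bK)$, we have $|\mu(f)-\mu(f_R)|\le q^{-2}$ for every $R$. As
$a^{-R}(P^-\cap K(1))a^R\subset K(1)$, the number $f_R(x)$ is the
$\mu_X$-average of $a^Rf$ over the orbit of $x$ under the compact open group
$U^+(O)K(1)\K^v$. For $x\in X(q^C)$, this orbit has measure at least $q^{-C'}$
by \eqref{eq:orbits}. By Lemma \ref{lem:mix} for $\mu_X$, we get
$|f_R-\mu_X(f)|\le q^{-2}$ on $X(q^C)$ once $R$ is large enough. With
\eqref{eq:tight}, this gives $|\mu(f)-\mu_X(f)|\le4q^{-2}<q^{-1}$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $T=\Ht(Y)^{1/A}$ and $\delta=1/(2A)$; if $\Ht(Y)$ is infinite, let $T$ tend
to infinity instead. If $T\le C\rr(Y)^2|\fa|$, the claim is trivial. Otherwise,
Lemma \ref{lem:good} gives a place to which Theorem \ref{th:place} applies, and
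the error is at most $CT^{-1}\|f\|_\infty$.
\end{proof}

\section{Partial lattices and quadratic bundles}\label{sec:appl}

From now on $p$ is odd. The groups $H$ will be products of spin groups of
dimension at least $3$. We map $\SL_2=\Spin_3$ diagonally into them, using a
ternary subspace of each split form. Its weights on the standard
representations are $0,\pm2$. So all our periods have type $\{2,4\}$, and
$e=1$.

\subsection{Periods of small height}

Let $T_i\to\infty$, and let $\LL$ be a nonprincipal ultrapower of
$\overline F$. Let $\LL_0\subset\LL$ consist of the classes of sequences whose
absolute logarithmic height is $o(\log T_i)$ along the ultrafilter. By the
usual height inequalities, $\LL_0$ is an algebraically closed field containing
$\overline F$. A sequence of subspaces of a fixed space has its limit defined
over $\LL_0$ if and only if its height is $T_i^{o(1)}$.

Replacing $(\iota,g)$ by $(\gamma\iota\gamma^{-1},\gamma\iota(y)g)$, with
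$\gamma\in G(F)$ and $y\in H(\A)$, changes none of $\mu_Y$, $\rr(Y)$, $\Ht(Y)$.
We call this a change of base point.

\begin{lemm}\label{lem:descent}
Fix $\rho>0$ and finitely many $F$-representations of $G$ whose sum has finite
kernel. Let $Y_i=(H_i,\iota_i,g_i)$ be periods of type $\{2,4\}$ such that
$\Ht_{g_i}\ge\rho$ on all $H_i$-invariant subspaces of each of these
representations. Assume that $\rr(Y_i)$ and $\Ht(Y_i)$ are at most
$T_i^{o(1)}$. Then after a change of base points, $\|g_i\|=T_i^{o(1)}$, and the
ultraproduct of the groups $\iota_i(H_i(\overline F))$ lies in a proper smooth
connected subgroup $S$ of $G_\LL$ defined over $\LL_0$.
\end{lemm}

\begin{proof}
Choose good places with $q_{v_i}=T_i^{o(1)}$ by Lemma \ref{lem:good}. The first
claim follows from Lemma \ref{lem:nondiv} and \eqref{eq:mahler}. There are then
vectors $w_i$, fixed by $H_i$ and not by $G$, with $\Ht_1(w_i)=T_i^{o(1)}$.
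Scale them so that one coordinate is $1$. Their limit lies in $V(\LL_0)$, and
we let $S$ be the reduced identity component of its stabilizer. The stabilizers
of vectors of $V$ form a bounded family, so taking identity components commutes
with the ultraproduct. As each $H_i$ is connected, $S$ has the required
property.
\end{proof}

\subsection{From partial lattices to periods}\label{sub:corr}

We use the notation of Theorem \ref{th:lattices}, and put
$\K_0=\prod\SO_Q(O_\pp)$. Each $\Lambda\in\PL(D,\mathcal G)$ gives exactly two
generators $\xi$ of $\bigwedge^\mm\Lambda$ with Gram determinant $D$. The
\emph{packet} of $\xi$ is the set of rational points of $\K_0\xi$. Such a point
$\xi'$ is decomposable and primitive over $R_\nu$. The saturated submodule
$\Lambda'$ that it defines and the quotient $R_\nu^d/\Lambda'$ have trivial
Steinitz class, so both are free. Thus $\Lambda'\in\PL(D,\mathcal G)$. It
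therefore suffices to prove the estimate of Theorem \ref{th:lattices} for the
average over one packet. By the theorems of Hasse--Minkowski and Witt, the
packet lies in $\SO_Q(F)\xi$.

Let $L=F\Lambda$. The stabilizer of $\xi$ is
$\bar H=\SO(L)\times\SO(L^\perp)$. Bases of $\Lambda$ and $\Lambda^\perp$ give
an embedding of $\bar H$ in $\bar G=\SO_Q\times\SL_\mm\times\SL_\nn$. It lifts
to
\[
\iota:H=\Spin(L)\times\Spin(L^\perp)\longrightarrow
G=\Spin_Q\times\SL_\mm\times\SL_\nn,
\]
where we omit $\Spin(L)$ and $\SL_\mm$ if $\mm=1$.

In the chosen basis, write $V_\Lambda\cap O_\nu^d=g_1c_1O_\nu^\mm$. Here
$g_1\in\SL_\mm(F_\nu)$, and $c_1$ is a scalar multiple of
$\diag(\pi_\nu^r,1,\dots,1)$ with $0\le r<\mm$. For
$x_1\in\SL_\mm(F)\backslash\SL_\mm(\A)$, let $\mathcal E(x_1)$ be the bundle
defined by the adelic matrix $x_1c_1$. This map has level $\nu$ and sends the
Haar measure to $\mu_\mm$. Define $g_2$ and $\mathcal E(x_2)$ in the same way
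from $\Lambda^\perp$, and put $g=(1,g_1,g_2)$. On
$\bar G(F)\backslash\bar G(\A)$, define
\[
\tilde f(x_0,x_1,x_2)=\sum_{k\in\K_0\,:\ x_0=\SO_Q(F)k}
f(k_\nu V_\Lambda,\mathcal E(x_1),\mathcal E(x_2)).
\]
This function is $O(\|f\|_\infty)$. Its Haar integral is
$c_0\int f\,d\mu_{\mathcal G}\,d\mu_\mm\,d\mu_\nn$, where $c_0>0$ depends only
on $F$ and $Q$.

Let $h\in\bar H(\A)$ and $\gamma\in\SO_Q(F)$ satisfy $\gamma h\in\K_0$. Then
$\gamma\xi$ lies in the packet. Moreover $\gamma$ identifies the two bundles
attached to $hg$ with the bundles spanned by $\gamma L$ and $\gamma L^\perp$.
For each point $\gamma\xi$ of the packet, the elements $h$ with
$\gamma h\in\K_0$ form one coset of $\bar H(\A)\cap\K_0$. Unfolding thus gives
\begin{equation}\label{eq:unfold}
\int_{\bar H(F)\backslash\bar H(\A)}\tilde f(hg)\,dh
=c\sum_{\xi'}f(V_{\Lambda'},\sh\Lambda',\sh\Lambda'^\perp),
\end{equation}
where the sum is over the packet and $c$ does not depend on $f$.

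We decompose the left side into orbits of $H(\A)$. The group
$\A^\times/F^\times\A^{\times2}$ is compact. So, using the spinor norm, we can
write $hg=\gamma^{-1}g'\kappa$ in $\bar G(\A)$, with $\gamma\in\SO_Q(F)$, with
$g'$ coming from $G(\A)$, and with $\kappa$ in a fixed compact subset of
$\SO_Q(\A)$. Put $Y_h=(H,\gamma\iota\gamma^{-1},g')$. The integral of
$\tilde f$ over the orbit $H(\A)hg$ is the $\mu_{Y_h}$-integral of
$x\mapsto\tilde f(x\kappa)$. This function has a level $\fa$ with
$|\fa|\ll q_\nu^j$.

Outside a fixed finite set, the bad places of $Y_h$ and the places ramified in
$F_H$ divide $D$. As $F_H$ is generated by at most two square roots, we get
\begin{equation}\label{eq:ram}
\rr(Y_h)\ll1+\log|D| .
\end{equation}

\begin{lemm}\label{lem:height}
There is $\theta>0$ such that $\Ht(Y_h)\ge|D|^\theta$ for all $h$, once $|D|$
is large enough.
\end{lemm}

\begin{proof}
We first bound the heights of the natural $H$-invariant objects. Up to bounded
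factors, they may be computed at $g$. The subspaces $L$ and $L^\perp$ have
height $q_\nu^\ell\ge|D|^{1/2}$. Let $B_1,B_2$ be the Gram matrices of
$\Lambda,\Lambda^\perp$. Since $Q$ is unimodular, both have determinant $D$ up
to a unit. If $\mm\ge3$, neither vanishes modulo a prime ideal, by the
assumption on $D$. If $\mm=1$, the same holds for $B_2$, because a hyperplane
in a nondegenerate space of dimension at least $4$ is not totally isotropic.
Hence
\[
\Ht_g(B_2)=\|{}^tg_2B_2g_2\|_\nu\ge|D|^{1/\nn},
\]
and similarly $\Ht_g(B_1)\ge|D|^{1/\mm}$ if $\mm\ge3$.

Suppose that the lemma fails along a sequence, and put $T_i=|D_i|$. In the
three standard representations of $G$, the only nonzero proper $H$-invariant
subspaces are $L$ and $L^\perp$. So Lemma \ref{lem:descent} applies and gives a
group $S$. We keep the notation $L,B_1,B_2$ for the limits of the conjugated
objects. By the bounds above, none of $L$, $\LL B_2$ and, if $\mm\ge3$,
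$\LL B_1$ is defined over $\LL_0$.

The group $\SO(L)\times\SO(L^\perp)$ is a maximal connected subgroup of
$\SO_d$, since the quotient $L\otimes L^\perp$ of the Lie algebras is
irreducible. For $k\ge3$ and odd $p$, the group $\SO_k$ is a maximal connected
subgroup of $\SL_k$, see \cite{Sei}. If a projection of $S$ to $\Spin_Q$,
$\SL_\mm$ or $\SL_\nn$ were not onto, it would therefore equal the projection
of $H$. That projection determines the pair $\{L,L^\perp\}$, or the line
$\LL B_1$, or the line $\LL B_2$, which would then be defined over $\LL_0$. So
all these projections are onto.

It follows that $S$ is semisimple, and that each simple factor of $G$ is the
image of exactly one simple factor of $S$. Since $S\ne G$, two simple factors
of $G$ come from the same factor of $S$. They have the same type, and they are
not both in $\Spin_Q$. The only possibility is that $\mm=\nn$ and that they are
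$\SL_\mm$ and $\SL_\nn$. The kernels of these two projections of $S$ then have
the same identity component. This is impossible, since $\Spin(L)$ is killed by
one projection and not by the other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lattices}]
We may assume that $|D|$ is large. Apply Theorem \ref{th:main} to each $Y_h$,
using \eqref{eq:ram} and Lemma \ref{lem:height}. Up to an error
$O(q_\nu^j|D|^{-\delta}\|f\|_\infty)$, the left side of \eqref{eq:unfold} is
the average over $h$ of the integral of $\tilde f$ on the $G(\A)$-orbit of
$\bar G(F)hg$.

The image of $G(\A)$ is normal in $\bar G(\A)$ and contains $g$. So the
averaged measure is invariant under $G(\A)$ and under $\bar H(\A)$. These two
groups generate $\bar G(\A)$, since the spinor norm of $\SO(L^\perp)(\A)$ is
onto when $\nn\ge3$. The averaged measure is therefore the Haar measure.
Dividing the resulting estimate by the one for $f=1$ proves the theorem.
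\end{proof}

\subsection{Representations of quadratic bundles}

\begin{proof}[Proof of Theorem \ref{th:LG}]
Let $G$ be the spin group of the generic fibre $F^d$ of $\mathcal E$, and let
$\K_{\mathcal E}\subset G(\A)$ be the stabilizer of $\mathcal E$. We write
$\mathcal M_\pp$ and $\mathcal E_\pp$ for the completed stalks. By
Hasse--Minkowski, we may identify the generic fibre of $\mathcal M$
isometrically with a subspace $L\subset F^d$. By Witt's theorem, there is an
adelic isometry $g$ such that $g_\pp^{-1}\mathcal M_\pp$ is primitive in
$\mathcal E_\pp$ for all $\pp$. Since $\dim L^\perp\ge3$, we can multiply $g$
on the left by an adelic isometry of $L^\perp$ so that it lifts to $G(\A)$.

Let $Y$ be the period defined by $H=\Spin(L^\perp)$ and $g$. If
$\gamma hg\in\K_{\mathcal E}$ for some $\gamma\in G(F)$ and $h\in H(\A)$, then
$\gamma$ embeds $\mathcal M$ as a subbundle of $\mathcal E$. The discriminant
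of $\mathcal M$ is a rational section of $(\det\mathcal M)^{-2}$ whose poles
are bounded in terms of $\mathcal E$. Outside a fixed finite set, the bad
places and the places ramified in $F_H$ are among its zeros. Hence
$\rr(Y)\ll2+|\deg\mathcal M|$.

Suppose that the theorem is false. Take a counterexample $\mathcal M_i$ for
each $A=i$. Let $-t_i$ be the largest degree of a line subbundle of
$\mathcal M_i$, and put $T_i=\exp t_i$. Then $\rr(Y_i)=T_i^{o(1)}$. The measure
$\mu_{Y_i}$ vanishes on the open set $G(F)\K_{\mathcal E}$, so Theorem
\ref{th:main} gives $\Ht(Y_i)\le T_i^{o(1)}$. By Riemann--Roch,
\begin{equation}\label{eq:slope}
\text{every nonzero subbundle of }\mathcal M_i\text{ has slope at most }-t_i+O(1).
\end{equation}
By \cite[Cor.~2.5]{Lan}, the same bound holds, with a larger constant, for the
subbundles of the pullback of $\mathcal M_i$ to any finite cover of
$\mathbf C$, when slopes are divided by the degree of the cover.

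The $H$-invariant subspaces of $F^d$ are the subspaces $W\subset L$ and their
orthogonals. Both $W$ and $W^\perp$ have height at $g$ comparable to
$(\#\FF)^{-\deg(W\cap\mathcal M)}$. So Lemma \ref{lem:descent} applies. We get
a proper Lie subalgebra $\mathfrak s$ of
$\mathfrak{so}_d=\bigwedge^2\LL^d$, defined over $\LL_0$, which contains
$\bigwedge^2L^\perp$ and is stable under $\Spin(L^\perp)$.

As $L^\perp$ is irreducible and nontrivial, we can write
\[
\textstyle\mathfrak s=\bigwedge^2L^\perp\oplus(L^\perp\otimes L_1)\oplus\mathfrak c,
\qquad L_1\subset L,\quad\mathfrak c\subset\bigwedge^2L .
\]
Put $W=L^\perp\oplus L_1$. Taking brackets shows that
\begin{equation}\label{eq:W}
\textstyle\bigwedge^2W\subset\mathfrak s,\qquad\mathfrak sW\subset W,\qquad
\text{the form has rank at least $3$ on }W .
\end{equation}
In particular $W\ne\LL^d$, so $W^\perp$ is a nonzero subspace of $L$.

Let $W',W''$ satisfy \eqref{eq:W}, and suppose that some $x\in W''$ is not
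orthogonal to $W'$. Then $W''$ contains $(\bigwedge^2W')x=W'\cap x^\perp$. By
the rank condition, this hyperplane contains a vector that cuts out a different
hyperplane of $W'$, and $W''$ contains that hyperplane too. So
$W'\subset W''$, and by symmetry $W'=W''$. Distinct subspaces satisfying
\eqref{eq:W} are thus orthogonal, and there are at most $d/3$ of them.

The conditions \eqref{eq:W} are defined over the algebraically closed field
$\LL_0$ and have finitely many solutions. Hence $W^\perp$ is defined over
$\LL_0$. It yields nonzero subbundles of normalized slope at least $-o(t_i)$ in
pullbacks of the $\mathcal M_i$. This contradicts the extension of
\eqref{eq:slope} to covers.
\end{proof}

\appendix
\section{Uniform decay of matrix coefficients}\label{app}

We prove Lemma \ref{lem:mix}. The statement for $\mu_X$ is proved in the same
way, with $G$ in place of $H$. Pull $f_1,f_2$ back to $H(F)\backslash H(\A)$,
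and write $H(F_v)$ as a product of split simply connected simple groups $H_j$.
By strong approximation \cite{Pra}, only the constants are invariant under all
the $H_j$. The projections onto the $H_j$-invariant vectors commute. So we may
work in a subrepresentation $\sigma$ in which one factor $H_j$ has no invariant
vector. The other factors act unitarily and commute with $H_j$, so it suffices
to bound the matrix coefficients of $H_j$.

If $H_j$ has rank one, it comes from the norm one group of a quaternion algebra
over a finite extension of $F$. Then $\sigma$ is tempered for $H_j$, by
Drinfeld's theorem \cite{Dri}, the Jacquet--Langlands correspondence \cite{JL}
and the description of the continuous spectrum by Eisenstein series. The bound
follows from \cite{CHH}.

In higher rank we use the angle argument of \cite{DJ}, which is valid in every
characteristic. Let $I\subset H_j(O)$ be an Iwahori subgroup, and let $e_I$ be
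the projection onto the $I$-fixed vectors of a unitary representation without
invariant vectors. For each simple affine reflection $s$, let $P_s$ be the
projection onto the vectors fixed by $I\cup IsI$. We have
$e_Ise_I=P_s+O(1/q)$, and $e_Iwe_I$ is the product of the $e_Ise_I$ along a
reduced word for $w$.

The residues of rank two in the building are generalized polygons with
parameters $(q,q)$. By the eigenvalue computation of \cite{FH}, we have
$\|P_sP_t-P_{s,t}\|\le\varepsilon=2q^{-1/2}$, where $P_{s,t}$ is the projection
onto the intersection of the two ranges. Put $N(\xi)=\max_s\|\xi-P_s\xi\|$. For
$\varepsilon\le1/2$, we get $\|\xi-P_{s,t}\xi\|\le4N(\xi)$, and hence
\[
\|[P_s,P_t]\xi\|\le8\varepsilon N(\xi).
\]
We also have $N(P_t\xi)\le2N(\xi)$.

Fix $l_0$ such that every reduced word of length $l_0$ contains all simple
reflections, and let $T$ be the product of the $P_s$ along such a word. Moving
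$1-P_s$ through $T$ until it meets $P_s$ gives $N(T\xi)\ll\varepsilon N(\xi)$.
Moreover $\|\xi-T\xi\|\le l_0N(\xi)$. For large $q$, the vectors $T^k\xi$
therefore converge to a vector fixed by all the $P_s$. This vector is
invariant, hence zero. Thus $\|\xi\|\ll N(\xi)$ for all $\xi$, and so
$\|T\|\ll\varepsilon$. Consequently
\[
\|e_Iwe_I\|\le q^{-\lfloor l(w)/l_0\rfloor/3}.
\]
The component of $\diag(\pi^R,\pi^{-R})$ in $H_j$ has length at least $R$. So
the averaging operator over its $H_j(O)$-double coset has norm at most
$q^{1-\theta R}$.

The group $H_j$ has no nontrivial finite-dimensional unitary representation, so
this bound applies to $\sigma\otimes\bar\sigma$. Let $\xi,\eta$ be unit vectors
fixed by the congruence subgroup of level $\pi^m$, and let $h$ lie in the above
double coset. Then
\[
|\langle h\xi,\eta\rangle|^2\le q^{2m\dim H}\,
\Av_{k,k'\in H_j(O)}|\langle khk'\xi,\eta\rangle|^2
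\le q^{2m\dim H+1-\theta R},
\]
which proves the lemma.\qed

\end{document}
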